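\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Sing}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{On the realization of cylindrical singular sets in mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

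\begin{document}

\begin{abstract}
We prove that almost every real-analytic submanifold of $\RR^{n+1}$ of dimension $k$, where $n/2<k\le n-1$, meets the singular set of every closed mean curvature flow with cylindrical singularities in a set of $k$-dimensional measure zero. In particular, for $n\ge3$ there are closed analytic submanifolds of codimension two, arbitrarily close to any given one, that lie in the singular set of no closed mean convex flow. In these dimensions no regularity condition, not even analyticity, characterizes singular sets.

The obstruction comes from a quantitative unique continuation estimate. A closed flow is determined to accuracy $\ep$, through all of its singularities, by about $|\log\ep|^{n/2}$ numbers, while an analytic $k$-dimensional submanifold requires about $|\log\ep|^{k}$. Curves in $\RR^3$ lie exactly on the borderline, and we leave that case open.
\end{abstract}

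\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the sets on which a mean curvature flow can become singular. A family of hypersurfaces $M_t\subset\RR^{n+1}$ moves by mean curvature if
\[
\frac{\partial x}{\partial t}=\vec H .
\]
A flow of closed hypersurfaces becomes singular in finite time, and it can be continued as a Brakke flow \cite{B78,I94}. By Huisken's monotonicity formula \cite{H90}, its blowups at a singular point, the \emph{tangent flows}, shrink self-similarly. The basic models are the cylinders $\mathbb S^{n-j}\times\RR^j$, $0\le j\le n-1$. They are the only generic models \cite{CM12}, and the only ones for mean convex flows \cite{W00,W03,W15}.

By a \emph{closed flow} we mean a unit-regular integral Brakke flow that, on an initial time interval, is a smooth multiplicity one flow of closed embedded hypersurfaces. We identify it with its spacetime support $\M\subset\RR^{n+1}\times[0,\infty)$, a compact set with time slices $M_t$. A singular point is \emph{$j$-cylindrical} if some tangent flow there is a multiplicity one shrinking $\mathbb S^{n-j}\times\RR^j$. We say that $\M$ \emph{has cylindrical singularities} if each singular point is $j$-cylindrical for some $j$. This includes every closed mean convex flow. The \emph{singular set} of $\M$ is
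\[
\Sing(\M)=\{p\in\RR^{n+1} : (p,s)\text{ is a singular point of }\M\text{ for some }s\}.
\]

Generic flows have finitely many singularities \cite{DHS26}, but the singular set can have dimension $n-1$. For instance, a thin tube around a round sphere $\mathbb S^k\subset\RR^{n+1}$ collapses onto a round sphere; for $k=1$, $n=2$ this is the marriage ring. This leads to the \textbf{realization problem}: which submanifolds are singular sets? For closed curves in $\RR^3$ it appears in Haslhofer's list of open problems \cite{Has25}.

\subsection{Failure of realization for analytic submanifolds}

The restrictions in the literature concern dimension and regularity. White \cite{W00} bounded the dimension of the singular set of a mean convex flow. Colding and Minicozzi \cite{CM16} placed the cylindrical singular set in Lipschitz submanifolds. Sun, Wang and Xue \cite{SWX25} improved this to $C^{2,\alpha}$ for degenerate singularities, and deduced that curves of lower regularity do not occur for mean convex flows in $\RR^3$.

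The recent constructions suggest a great deal of freedom. J.~Chen \cite{Ch26} prescribed finite singular sets in $\RR^3$. Huang and Zhao \cite{HZ25} used Tikhonov-type solutions to produce infinite-dimensional families of incomplete, non-product flows that become singular along a line. Tsiamis \cite{Ts26} realized an arbitrary closed subset of a linear subspace of codimension at least two, after a small smooth change of the ambient metric. One might therefore expect every sufficiently regular submanifold to occur.

Our main result shows that, above half the dimension of the flow, almost none does. To say what ``almost'' means, we perturb a submanifold by a random power series. Let $Q=[-\frac12,\frac12]^{n+1}$, and let $\mathcal A$ be the set of all families $a=(a_\alpha)_{\alpha\in\NN^{n+1}}$ with $a_\alpha\in[-1,1]^{n+1}$. We give $\mathcal A$ the product topology and the product $\mathbb P$ of the normalized Lebesgue measures. Set
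\begin{equation}\label{e:Fa}
F_a(x)=x+\kappa\sum_{\alpha}a_\alpha x^\alpha,\qquad x\in Q .
\end{equation}
Here $\kappa>0$ is any constant so small that $|DF_a-I|\le\frac12$ on $Q$ for all $a$. Each $F_a$ is then a real-analytic embedding of $Q$.

\begin{Thm}\label{t:main}
Let $n/2<k\le n-1$, let $\Gamma\subset Q$ be a $k$-dimensional $C^1$ submanifold, and put $\Gamma_a=F_a(\Gamma)$. There is a set $\mathcal Z\subset\mathcal A$, of measure zero and of first category, such that for every $a\notin\mathcal Z$
\[
\mathcal H^k\big(\Gamma_a\cap\Sing(\M)\big)=0
\]
for \emph{every} closed flow $\M$ with cylindrical singularities.
\end{Thm}

For a single flow the conclusion is elementary. The content of the theorem is that $\mathcal Z$ does not depend on the flow. The dimension of the cylinders is unrestricted, and the singularities may occur at different times. Since $\kappa$ can be arbitrarily small, we obtain the following after scaling.

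\begin{Cor}\label{c:main}
Let $n/2<k\le n-1$. Every closed real-analytic $k$-dimensional submanifold of $\RR^{n+1}$ is a $C^\infty$ limit of closed real-analytic submanifolds, no open piece of which lies in the singular set of a closed mean convex flow.
\end{Cor}

This covers the largest possible dimension $k=n-1$ for every $n\ge3$. For example, the round $\mathbb S^2\subset\RR^4$ is a singular set, but almost none of its analytic perturbations is. As far as we know, these are the first closed analytic submanifolds of codimension at least two that have been shown not to occur.

If the submanifold is closed, the flow need not be, and it may have arbitrary singularities elsewhere.

\begin{Thm}\label{t:general}
In Theorem \ref{t:main}, let $\Gamma$ be smooth and closed, and let $a\notin\mathcal Z$. Then no unit-regular integral Brakke flow in $\RR^{n+1}$ of finite entropy has a $k$-cylindrical singularity at every point of $\Gamma_a\times\{T\}$, for any time $T$. If $k=n-1$, the word ``$k$-cylindrical'' can be replaced by ``cylindrical''.
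\end{Thm}

\begin{Rem}
These results do not solve the realization problem. They say nothing when $k\le n/2$. In particular they do not decide Haslhofer's question on curves in $\RR^3$, where $k=n/2$; see Remark \ref{r:border}. They also do not exhibit an explicit submanifold that fails to occur.
\end{Rem}

\subsection{Quantitative unique continuation for closed flows}

Unique continuation says that two different flows cannot be too close. It was proved at compact singularities in \cite{MS23,DH25}, and for small global graphs over a cylinder in \cite{HZ25}. The examples of \cite{HZ25} show that it fails for incomplete flows. We use a quantitative form of it to show that closed flows are scarce. Write $\M_{\ge\delta}=\M\cap\{t\ge\delta\}$, and let $d_H$ be the Hausdorff distance in $\RR^{n+1}\times\RR$.

\begin{Thm}\label{t:count}
Let $n\ge2$. The closed flows in $\RR^{n+1}$ with cylindrical singularities form a countable union of classes $\mathfrak F$, each of which has constants $\delta,C>0$ with the following properties. Every flow in $\mathfrak F$ is smooth on $[0,\delta]$. For every $\ep\in(0,\frac12)$, the class $\mathfrak F$ can be divided into at most
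\[
\exp\big(C|\log\ep|^{1+\frac n2}\big)
\]
parts, so that $d_H(\M_{\ge\delta},\M'_{\ge\delta})\le\ep$ whenever $\M$ and $\M'$ belong to the same part.
\end{Thm}

Analyticity of the time slices would only give the exponent $1+n$, which is too large to be of use here. The better exponent is the one for the linear heat equation. It does not come from decay of the Fourier coefficients of a single solution. Instead we bound the frequency of the \emph{difference} of two solutions by the logarithm of its size. A Lipschitz stability estimate then carries the count through all later singularities. Finally, the singular set is the locus where the spacetime track has a peak, so it inherits the count. Analytic $k$-dimensional submanifolds have exponent $1+k$, and Theorem \ref{t:main} follows by comparing the two exponents.

Several of the ingredients have predecessors. The frequency calculation is the classical one of \cite{AN67,BT73}. Logarithmic bounds for the frequency of a difference are known in the theory of attractors \cite{Kuk07}, and determining modes go back to \cite{FP67}. Our stability estimate is a quantitative version of the nonfattening theorem of Hershkovits and White \cite{HW20}, and it relies on the mean convex neighborhood theorem of Bamler and Lai \cite{BL25}. The comparison of metric entropies as a way to prove that a map is not onto goes back to Kolmogorov and Vitushkin, see \cite{KT59}; Shirikyan \cite{Sh08} used it to disprove exact controllability of the Euler equations.

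\section{Mean curvature flow near cylindrical singularities}

In this section we prove two facts on the spacetime track. It has a nondegenerate peak in some direction at each cylindrical singularity, and it depends in a Lipschitz way on an early time slice.

\subsection{Peaks}

\begin{Lem}\label{l:expansion}
Let $(p,s)$ be a $j$-cylindrical point of a unit-regular integral Brakke flow $\M$ of finite entropy. Let $\Pi$ be the orthogonal projection whose kernel is the axis of the cylinder. Then, as $(x,t)\to(p,s)$ within $\M$,
\begin{equation}\label{e:expansion}
t-s=-\frac{|\Pi(x-p)|^2}{2(n-j)}+o(|x-p|^2).
\end{equation}
\end{Lem}

\begin{proof}
By \cite{CM15}, the tangent flow at $(p,s)$ is unique, axis included. Its mass tends locally to zero as $t\uparrow0$. By the monotonicity formula, its support is therefore the paraboloid $\{t=-|\Pi x|^2/(2(n-j))\}$.

Let $(x_l,t_l)\to(p,s)$ in $\M\setminus\{(p,s)\}$, and rescale about $(p,s)$ by $r_l=\max\{|x_l-p|,|t_l-s|^{1/2}\}$. The Gaussian density is at least one on $\M$ and is upper semicontinuous. So every limit of the rescaled points lies on the paraboloid. This proves \eqref{e:expansion} with error $o(r_l^2)$, which in turn gives $r_l=O(|x_l-p|)$.
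\end{proof}

Let $\K\subset\RR^{n+1}\times\RR$ be compact, let $1\le i\le n+1$, and let $m\ge1$ be an integer. We call $(p,s)\in\K$ an \emph{$(i,m)$-peak} of $\K$ if
\begin{equation}\label{e:peak}
t-s\le-\frac{v^2}{2n+2}+|\xi|
\end{equation}
for all $v,t\in\RR$ and $\xi\in\RR^{n+1}$ such that $(p+ve_i+\xi,t)\in\K$ and $|v|,|\xi|,|t-s|<1/m$.

\begin{Lem}\label{l:peak}
\begin{enumerate}
\item A cylindrical singular point of a closed flow $\M$ is an $(i,m)$-peak of $\M$ for some $i$ and $m$.
\item If $(p_l,s_l)$ is an $(i,m)$-peak of $\K_l$, with $(p_l,s_l)\to(p,s)$ and $d_H(\K_l,\K)\to0$, then $(p,s)$ is an $(i,m)$-peak of $\K$.
\item Let $(p,s)$ and $(p+ve_i,s')$ be $(i,m)$-peaks of $\K$ and $\K'$ respectively. If $|v|<\frac1m$, $|s-s'|\le\frac1{2m}$ and $d_H(\K,\K')\le\ep<\frac1{2m}$, then
\[
v^2\le4(n+1)\ep .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Since $\tr\Pi=n+1-j$, there is an $i$ with $|\Pi e_i|^2\ge\frac{n+1-j}{n+1}$. Then $\gamma:=\frac{|\Pi e_i|^2}{2(n-j)}>\frac1{2n+2}$. For $x=p+ve_i+\xi$, formula \eqref{e:expansion} gives
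\[
t-s\le-\gamma v^2+|v||\xi|+o(v^2+|\xi|^2).
\]
This implies \eqref{e:peak} when $m$ is large.

(2) Clearly $(p,s)\in\K$. A point $(p+ve_i+\xi,t)\in\K$ is a limit of points $(p_l+ve_i+\xi_l,t_l)\in\K_l$ with $\xi_l\to\xi$ and $t_l\to t$. The conditions $|v|,|\xi|,|t-s|<1/m$ are open, so \eqref{e:peak} passes to the limit.

(3) There is a point $(p+ve_i+\xi,t)\in\K$ with $|\xi|\le\ep$ and $|t-s'|\le\ep$. By \eqref{e:peak},
\[
s'-s\le-\frac{v^2}{2n+2}+2\ep .
\]
By symmetry, the same bound holds for $s-s'$. Now add the two inequalities.
\end{proof}

\subsection{Stability through the singularities}

We use the mean convex neighborhood theorem in the following form.

\begin{Thm}[Bamler--Lai \cite{BL25}]\label{t:BL}
Let $(p,s)$ be a cylindrical singular point of a closed flow $\M$. Then there are an open ball $U\ni p$, an open interval $I\ni s$ and a continuous function $u:U\to I$ such that
\[
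\M\cap(U\times I)=\{(x,u(x)):x\in U\}.
\]
\end{Thm}

The case $j=0$ follows from \cite{H84}, and the case $j=1$ was first proved in \cite{CHH22,CHHW22}. For a mean convex flow the theorem is not needed, since $u$ is then the arrival time.

Note that $H\ne0$ at the regular points in $U\times I$. Indeed, different time slices are disjoint there, so the normal velocity does not change sign near a regular point. If it vanished at the point, the strong maximum principle would make the flow locally static at earlier times, which contradicts disjointness. Hence $u$ is smooth near a regular point, with $\na u\neq0$.

We also recall weak set flows \cite{I94,AS96,HW23}. A closed set $Z\subset\RR^{n+1}\times[\delta,\infty)$ is a \emph{weak set flow} if it passes the following test at each $(x_1,t_1)\in Z$ with $t_1>\delta$. Whenever $\phi$ is smooth and its restriction to $Z\cap\{t\le t_1\}$ has a local minimum at $(x_1,t_1)$, we have $\phi_t\le\tr_S\na^2\phi$ at that point, for some $n$-plane $S$ orthogonal to $\na\phi$. The support of an integral Brakke flow is a weak set flow. The \emph{avoidance principle} says that two weak set flows, one of them compact, remain disjoint if they are disjoint at time $\delta$.

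The test is local, and it holds trivially at interior points of $Z$. By the usual first and second derivative conditions, it also holds at a boundary point near which $Z=\{\zeta\ge0\}$, provided $\zeta$ is smooth, $\na\zeta\ne0$, and $\mathcal E[\zeta]\le0$ at the point. Here
\[
\mathcal E[\zeta]:=\zeta_t-\Delta\zeta+\frac{\na^2\zeta(\na\zeta,\na\zeta)}{|\na\zeta|^2}.
\]

\begin{Pro}\label{p:stability}
Let $\M$ be a closed flow with cylindrical singularities that is smooth on $[0,\delta]$. There is an integer $L$ with the following property. If $0<\ep\le1/L$ and $\M'$ is a closed flow whose slice $M'_\delta$ lies within distance $\ep$ of $M_\delta$, then $\M'_{\ge\delta}$ lies within distance $L\ep$ of $\M_{\ge\delta}$.
\end{Pro}

\begin{proof}
We construct a barrier that is a time shift near the singular points and a normal displacement away from them.

\textbf{Step 1: A distance function.} Put
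\[
g(x,t)=\inf\{|t-s|:(x,s)\in\M\},\qquad \rho(x,t)=\dist(x,M_t).
\]
The singular points form a compact subset of $\{t>\delta\}$. By Theorem \ref{t:BL}, this set has an open neighborhood $\V\subset\{t>\delta\}$ in which, locally, $g=|t-u(x)|$. Here $u>\delta$ is a function as in that theorem. Choose smaller open neighborhoods $\V_0\Subset\V_1\Subset\V$, and a smooth function $0\le\chi\le1$ that equals $1$ on $\V_1$ and has compact support in $\V$. Define
\[
\Psi=\chi g+(1-\chi)\rho ,
\]
where a term is omitted if its coefficient vanishes. Then $\Psi\ge\dist(\,\cdot\,,\M_{\ge\delta})$ on $\{t\ge\delta\}$, and $\Psi=\rho$ at time $\delta$.

Near a regular point of $\M$, the function $\rho$ is the absolute value of a smooth signed distance. If the point lies in $\V$, we choose the sign to agree with that of $t-u(x)$. So near every regular point we have $\Psi=|\psi|$, where $\psi$ is smooth, $\na\psi\ne0$ and $\{\psi=0\}=\M$. Since $\M$ moves by mean curvature, the smooth function $\mathcal E[\psi]$ vanishes on $\M$. Therefore $|\mathcal E[\psi]|\le C|\psi|$ near the point.

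The set $\M_{\ge\delta}\setminus\V_0$ is compact and consists of regular points. Hence there are a constant $A>0$ and a compact neighborhood $\W$ of $\M_{\ge\delta}$ in $\{t\ge\delta\}$ with these properties:
\begin{itemize}
\item $\Psi$ is continuous on $\W$, and it vanishes there exactly on $\M$;
\item near each point of $\W\setminus(\V_0\cup\M)$, the function $\Psi$ is smooth, $\na\Psi\ne0$, and $\mathcal E[\Psi]\le A\Psi$.
\end{itemize}

\textbf{Step 2: The barrier.} Let
\[
R=\{(x,t)\in\W:\Psi(x,t)<2\ep e^{A(t-\delta)}\},\qquad Z=\{t\ge\delta\}\setminus R .
\]
If $\ep$ is small, the closure of $R$ lies in the interior of $\W$ relative to $\{t\ge\delta\}$. In particular $Z$ is closed. We claim that $Z$ is a weak set flow. Let $(x_1,t_1)$ be a boundary point of $Z$ with $t_1>\delta$, so that $\Psi(x_1,t_1)=2\ep e^{A(t_1-\delta)}$.

Suppose first that $(x_1,t_1)\notin\V_0$. Near this point $Z=\{\zeta\ge0\}$, where $\zeta=e^{-A(t-\delta)}\Psi-2\ep$. Since
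\[
\mathcal E[\zeta]=e^{-A(t-\delta)}\big(\mathcal E[\Psi]-A\Psi\big)\le0,
\]
the test holds.

Suppose next that $(x_1,t_1)\in\V_0$. Near this point $\Psi=|t-u(x)|$. The set
\[
Y=\{(x,t):t-u(x)=t_1-u(x_1)\}
\]
contains $(x_1,t_1)$ and is locally a time translate of $\M$. So $Y$ passes the test at $(x_1,t_1)$. On $Y\cap\{t\le t_1\}$ we have $\Psi=2\ep e^{A(t_1-\delta)}\ge2\ep e^{A(t-\delta)}$, so this part of $Y$ lies in $Z$. Thus a local minimum of $\phi$ on $Z\cap\{t\le t_1\}$ at $(x_1,t_1)$ is also a local minimum on $Y\cap\{t\le t_1\}$. Hence $Z$ passes the test, and the claim is proved.

\textbf{Step 3: Conclusion.} For small $\ep$ we have $M'_\delta\times\{\delta\}\subset R$. By the avoidance principle, $\M'_{\ge\delta}\subset R$. If $T$ is an upper bound for $t$ on $\W$, then every point of $R$ lies within distance $2\ep e^{A(T-\delta)}$ of $\M_{\ge\delta}$. Taking $L$ large finishes the proof.
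\end{proof}

\section{Unique continuation of closed flows}

In this section we prove Theorem \ref{t:count}. Let $\Sigma\subset\RR^{n+1}$ be a smooth closed embedded hypersurface. Choose $\sigma=\sigma(\Sigma)>0$ so small that the normal graph of any $f$ with $\|f\|_{C^3(\Sigma)}\le\sigma$ lies in a tubular neighborhood of $\Sigma$. For such graphs, mean curvature flow takes the form
\begin{equation}\label{e:graph}
f_t=G^{ij}(x,f,\na f)\na_i\na_jf+b(x,f,\na f),
\end{equation}
where $G$ and $b$ are smooth, and $G$ is symmetric and uniformly positive definite. Throughout this section $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(\Sigma)$, and constants depend only on $\Sigma$ and $\delta$ unless stated otherwise.

\subsection{Frequency of a difference}

\begin{Lem}\label{l:frequency}
Let $f$ and $\tilde f$ be smooth solutions of \eqref{e:graph} on $\Sigma\times[0,\delta]$, with $C^3(\Sigma)$-norms at most $\sigma$ at every time. Put $w=f-\tilde f$. If $0<\ep\le\frac12$ and $\|w(\delta)\|\ge\ep$, then
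\[
\|\na w(\delta)\|^2\le C_1|\log\ep|\,\|w(\delta)\|^2 .
\]
\end{Lem}

\begin{proof}
Write $G=G(x,f,\na f)$ and $\mathcal Lw=-\Div(G\na w)$. The $C^3$ bound and \eqref{e:graph} show that $\na G$ and $G_t$ are bounded. Subtracting the two equations, we get
\[
w_t=-\mathcal Lw+h,\qquad |h|\le C(|w|+|\na w|).
\]
Define
\[
I=\|w\|^2,\qquad D=\la\mathcal Lw,w\ra=\int_\Sigma G(\na w,\na w),\qquad N=\frac DI .
\]
Then $\|h\|^2\le C(I+D)$, and
\begin{equation}\label{e:I}
I'=-2D+2\la h,w\ra\le-D+CI .
\end{equation}
Since $I(\delta)>0$, this shows that $I>0$ on $[0,\delta]$.

Because $\Sigma$ is closed, $\mathcal L$ is self-adjoint at each time. Using also $\la\mathcal Lw-Nw,w\ra=0$, we compute
\begin{align*}
IN'=D'-NI'&=2\la\mathcal Lw-Nw,w_t\ra+\int_\Sigma G_t(\na w,\na w)\\
&\le-2\|\mathcal Lw-Nw\|^2+2\la\mathcal Lw-Nw,h\ra+CD\\
&\le\tfrac12\|h\|^2+CD\le C(I+D).
\end{align*}
Hence $(1+N)'\le C(1+N)$, and so $1+N(t)\ge e^{-C\delta}(1+N(\delta))$ for $0\le t\le\delta$. By \eqref{e:I} we have $(\log I)'\le-(1+N)+C$. Integration gives
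\[
\delta e^{-C\delta}\big(1+N(\delta)\big)\le\log I(0)-\log I(\delta)+C\delta .
\]
As $I(0)\le C$ and $I(\delta)\ge\ep^2$, we conclude that $N(\delta)\le C|\log\ep|$. The lemma follows since $G$ is uniformly positive definite.
\end{proof}

Let $P_\ep$ be the orthogonal projection onto the span of the eigenfunctions of $-\Delta_\Sigma$ with eigenvalue at most $2C_1|\log\ep|$. By Weyl's law,
\begin{equation}\label{e:Weyl}
\operatorname{rank}P_\ep\le C|\log\ep|^{n/2}.
\end{equation}
These modes determine the solution at time $\delta$ up to a power of $\ep$.

\begin{Pro}\label{p:modes}
Let $w$ be as in Lemma \ref{l:frequency}, and let $0<\ep\le\frac12$. If $\|P_\ep w(\delta)\|\le\ep/2$, then
\[
\sup_\Sigma|w(\delta)|\le C_2\,\ep^{\frac2{n+2}} .
\]
\end{Pro}

\begin{proof}
Write $w=w(\delta)$. If $\|w\|\ge\ep$, then Lemma \ref{l:frequency} gives
\[
\|w-P_\ep w\|^2\le\frac{\|\na w\|^2}{2C_1|\log\ep|}\le\frac12\|w\|^2 .
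\]
It follows that $\|w\|\le\sqrt2\|P_\ep w\|<\ep$, a contradiction. So $\|w\|<\ep$.

Let $\eta=\sup|w|$. Since $w$ is bounded in $C^1$, we have $|w|\ge\eta/2$ on a ball of radius $c\eta$. Hence $\eta^{n+2}\le C\|w\|^2\le C\ep^2$.
\end{proof}

\subsection{Counting the flows}

\begin{proof}[Proof of Theorem \ref{t:count}]
The space of smooth closed embedded hypersurfaces with the $C^3$ topology is second countable. It is covered by the open sets consisting of normal graphs over some $\Sigma$ with $\|f\|_{C^3}<\sigma(\Sigma)$. So countably many $\Sigma$ suffice to cover it.

Take one of these $\Sigma$, a rational $\delta>0$ and an integer $L\ge1$. Let $\mathfrak F=\mathfrak F(\Sigma,\delta,L)$ be the class of closed flows with cylindrical singularities such that
\begin{itemize}
\item for $0\le t\le\delta$ the flow is smooth, and $M_t$ is the normal graph over $\Sigma$ of a function $f(\cdot,t)$ with $C^3$-norm at most $\sigma$;
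\item the conclusion of Proposition \ref{p:stability} holds with the constant $L$.
\end{itemize}
By Proposition \ref{p:stability}, every closed flow with cylindrical singularities belongs to one of these countably many classes.

Fix a class and a small $\eta>0$. The functions $P_\eta f(\cdot,\delta)$ lie in a ball of fixed radius in a Euclidean space of dimension $\operatorname{rank}P_\eta$. By \eqref{e:Weyl}, this ball can be divided into at most
\[
(C/\eta)^{\operatorname{rank}P_\eta}\le\exp\big(C|\log\eta|^{1+\frac n2}\big)
\]
sets of diameter at most $\eta/2$. We divide $\mathfrak F$ accordingly.

Let $\M$ and $\M'$ belong to the same part. By Proposition \ref{p:modes}, each of $M_\delta$ and $M'_\delta$ lies within distance $C_2\eta^{2/(n+2)}$ of the other. Both flows are stable with constant $L$. So, for $\eta$ small in terms of $L$,
\[
d_H(\M_{\ge\delta},\M'_{\ge\delta})\le LC_2\,\eta^{\frac2{n+2}} .
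\]
Choosing $\eta$ to make the right side equal to $\ep$ proves the theorem for small $\ep$. Enlarging $C$ covers the remaining $\ep<\frac12$.
\end{proof}

\section{Counter-examples}

In this section we prove Theorem \ref{t:main}. We first cover the exceptional coefficients by countably many closed sets, and then show that each of these has measure zero. We write $|E|$ for the Lebesgue measure of $E\subset\RR^k$.

\subsection{The exceptional set}

Near each of its points, $\Gamma$ is a graph over some $k$ of the coordinates. So $\Gamma$ is covered by countably many $C^1$ charts $\varphi:\Omega\to\Gamma$, each of which inverts a coordinate projection $x\mapsto y=(x_{j_1},\dots,x_{j_k})$. Note that $\Omega\subset[-\frac12,\frac12]^k$. Consider the following data, for which there are countably many choices:
\begin{itemize}
\item a class $\mathfrak F$ from Theorem \ref{t:count}, with its constant $\delta$;
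\item integers $1\le i\le n+1$ and $m\ge1$, and a closed interval $J$ of length $\frac1{2m}$ with rational endpoints;
\item one of the charts $\varphi$, and a closed cube $B\subset\Omega$ with rational vertices and sides parallel to the axes.
\end{itemize}

Let $\mathfrak K$ be the closure of $\{\M_{\ge\delta}:\M\in\mathfrak F\}$ in the complete metric space of nonempty compact subsets of spacetime, with the metric $d_H$. By Theorem \ref{t:count}, for each $\ep\in(0,\frac12)$ the set $\mathfrak K$ is covered by at most $\exp(C|\log\ep|^{1+n/2})$ sets of diameter at most $\ep$. In particular $\mathfrak K$ is compact.

For $a\in\mathcal A$ and $\K\in\mathfrak K$, define
\[
E(a,\K)=\big\{y\in B:\big(F_a(\varphi(y)),s\big)\text{ is an $(i,m)$-peak of $\K$ for some }s\in J\big\}.
\]
This set is closed by Lemma \ref{l:peak}(2). To the given data we associate
\begin{equation}\label{e:X}
X=\big\{a\in\mathcal A:|E(a,\K)|\ge\tfrac23|B|\text{ for some }\K\in\mathfrak K\big\}.
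\end{equation}
Let $\mathcal Z$ be the union of the countably many sets $X$.

\begin{Lem}\label{l:cover}
If $\mathcal H^k(\Gamma_a\cap\Sing(\M))>0$ for some closed flow $\M$ with cylindrical singularities, then $a\in\mathcal Z$.
\end{Lem}

\begin{proof}
Choose a class $\mathfrak F$ containing $\M$, and put $\K=\M_{\ge\delta}$. The map $F_a\circ\varphi$ is locally Lipschitz. So, for one of the charts, the set of $y\in\Omega$ with $F_a(\varphi(y))\in\Sing(\M)$ has positive measure.

All singular times exceed $\delta$. By Lemma \ref{l:peak}(1), each such $y$ has $i$, $m$, $J$ and $s\in J$ for which $(F_a(\varphi(y)),s)$ is an $(i,m)$-peak of $\K$. There are countably many triples $(i,m,J)$, so one triple works on a set of positive measure. By the Lebesgue density theorem, this set fills at least two thirds of some rational cube $B\subset\Omega$.
\end{proof}

\begin{Lem}\label{l:closed}
Each set $X$ is closed in $\mathcal A$.
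\end{Lem}

\begin{proof}
Let $a^l\to a$, and let $|E(a^l,\K_l)|\ge\frac23|B|$. Then $F_{a^l}\to F_a$ uniformly on $Q$. After passing to a subsequence, $\K_l\to\K\in\mathfrak K$. By Lemma \ref{l:peak}(2) and the compactness of $J$, a point that lies in infinitely many of the sets $E(a^l,\K_l)$ lies in $E(a,\K)$. Hence
\[
|E(a,\K)|\ge\limsup_l|E(a^l,\K_l)|\ge\tfrac23|B|. \qedhere
\]
\end{proof}

\subsection{The measure estimate}

\begin{Pro}\label{p:null}
If $k>n/2$, then $\mathbb P(X)=0$ for each set $X$ in \eqref{e:X}.
\end{Pro}

\begin{proof}
Let $d$ be a large integer. Consider the monomials $x^\alpha$ that involve only $x_{j_1},\dots,x_{j_k}$ and have degree between $d$ and $2d$. Their number $q$ satisfies $q\ge c(k)d^k$. We let the $i$-th components of their coefficients vary, and freeze all other components of $a$. This determines a slice $X'\subset[-1,1]^q$ of $X$. We will bound its measure independently of the frozen components.

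For $a,a'\in X'$ we have
\[
F_{a'}(\varphi(y))=F_a(\varphi(y))+P(y)e_i ,
\]
where $P$ is a polynomial of degree at most $2d$ whose coefficients are $\kappa(a'_{\alpha,i}-a_{\alpha,i})$. If $d$ is large, then
\[
\sup_B|P|\le2\kappa\sum_{\beta\in\NN^k,\ |\beta|\ge d}2^{-|\beta|}<\frac1m .
\]

Let $C_B$ be the constant of Lemma \ref{l:poly}, and put
\[
\lambda=4\log C_B+4,\qquad\ep=e^{-\lambda d}.
\]
For large $d$ we have $\ep<\frac1{2m}$. Cover $\mathfrak K$ by at most $\exp(C(\lambda d)^{1+n/2})$ sets of diameter at most $\ep$. For each $a\in X'$ choose some $\K_a\in\mathfrak K$ with $|E(a,\K_a)|\ge\frac23|B|$.

Suppose that $\K_a$ and $\K_{a'}$ belong to the same set of the cover. The set $E=E(a,\K_a)\cap E(a',\K_{a'})$ has measure at least $|B|/3$. At each $y\in E$, Lemma \ref{l:peak}(3) applies with $v=P(y)$. Therefore
\[
\sup_E|P|\le2\sqrt{(n+1)\ep}.
\]
By Lemma \ref{l:poly}, for large $d$,
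\[
\max_\alpha|a'_{\alpha,i}-a_{\alpha,i}|\le\frac{2\sqrt{n+1}}{\kappa}\,C_B^{2d}e^{-\lambda d/2}
=\frac{2\sqrt{n+1}}{\kappa}\,e^{-2d}\le e^{-d}.
\]

Thus $X'$ is covered by at most $\exp(C(\lambda d)^{1+n/2})$ cubes of side $e^{-d}$, and each cube has measure at most $e^{-dq}$. The set $X$ is measurable by Lemma \ref{l:closed}, so Fubini's theorem gives
\begin{equation}\label{e:compare}
\mathbb P(X)\le\exp\big(C(\lambda d)^{1+\frac n2}-c(k)\,d^{\,1+k}\big).
\end{equation}
The constants $C$, $\lambda$ and $c(k)$ do not depend on $d$. Since $k>n/2$, the right side tends to zero as $d\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:closed} and Proposition \ref{p:null}, the set $\mathcal Z$ is a countable union of closed sets of measure zero. Nonempty open subsets of $\mathcal A$ have positive measure, so these closed sets are nowhere dense. Hence $\mathcal Z$ has measure zero and is of first category. For $a\notin\mathcal Z$, the conclusion is Lemma \ref{l:cover}.
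\end{proof}

\begin{Rem}\label{r:border}
If $k=n/2$, the two powers of $d$ in \eqref{e:compare} coincide. The constant $C$ depends on the class $\mathfrak F$, and we have no bound on it that is uniform over the classes. This is where the argument stops for curves in $\RR^3$.
\end{Rem}

\section{Counter-examples for general flows}

In this section we prove Theorem \ref{t:general}. We show that a closed $k$-dimensional manifold of $k$-cylindrical points is surrounded by a tube that forms a closed flow by itself. Closely related arguments appear in \cite{CM16}.

\begin{Pro}\label{p:tube}
Let $\M$ be a unit-regular integral Brakke flow in $\RR^{n+1}$ of finite entropy, and let $\Gamma$ be a smooth closed $k$-dimensional submanifold, $1\le k\le n-1$. Suppose that every point of $\Gamma\times\{T\}$ is $k$-cylindrical. Then $\Gamma=\Sing(\M')$ for a closed flow $\M'$ with cylindrical singularities.
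\end{Pro}

\begin{proof}
Let $\Theta_k$ be the Gaussian density of the shrinking $\mathbb S^{n-k}\times\RR^k$. For $p\in\Gamma$ and $r>0$, let $\M^{p,r}$ be the parabolic rescaling of $\M$ about $(p,T)$ by the factor $1/r$, restricted to negative times.

\textbf{Step 1: All limits split.} The Gaussian density ratio of $\M$ at $(p,T)$ and scale $r$ is continuous in $p$, and it decreases to $\Theta_k$ as $r\downarrow0$. By Dini's theorem the convergence is uniform on $\Gamma$.

Let $p_l\to p$ in $\Gamma$ and $r_l\to0$. A subsequence of $\M^{p_l,r_l}$ converges to an integral Brakke flow $\mathcal N$, and $r_l^{-1}(\Gamma-p_l)$ converges to $V=T_p\Gamma$. The density ratios of $\mathcal N$ equal $\Theta_k$ at all scales and at all points of $V\times\{0\}$. By the equality case of the monotonicity formula \cite{W97},
\begin{equation}\label{e:split}
\mathcal N_t=\sqrt{-t}\,(S\times V),\qquad t<0,
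\end{equation}
where $S$ is an integral varifold shrinker in $V^\perp$ with Gaussian area $\Theta_k$.

\textbf{Step 2: All limits are round.} Fix a metric for the weak convergence of the spacetime measures $d\mu_t\,dt$ on $\{t<0\}$. Let $\omega(\mathcal N)$ be the distance from a flow $\mathcal N$ to the compact family of multiplicity one shrinking cylinders $\mathbb S^{n-k}\times\RR^k$ centered at the origin.

There is an $\omega_0>0$ such that a limit \eqref{e:split} with $\omega(\mathcal N)\le\omega_0$ has $\omega(\mathcal N)=0$. Indeed, if $\omega(\mathcal N)$ is small, Allard's theorem \cite{All72} shows that $S$ has a smooth closed component that is $C^2$-close to the round sphere. This component is an embedded convex shrinker, so it is round \cite{H90,AL86}. It accounts for all of the Gaussian area of $S$, so it is all of $S$.

Now suppose that $\omega(\M^{p_l,r_l})\ge\omega_1$ along a sequence with $r_l\to0$, where $0<\omega_1\le\omega_0$. For each $l$, the function $r\mapsto\omega(\M^{p_l,r})$ is continuous, and its lower limit at $r=0$ is zero. So it equals $\omega_1$ at some $r_l'\le r_l$. A limit of $\M^{p_l,r_l'}$ then has $\omega=\omega_1$, which is impossible. Hence every limit in Step 1 is the multiplicity one shrinking cylinder with axis $T_p\Gamma$.

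\textbf{Step 3: The tube.} By unit-regularity and the local regularity theorem \cite{B78,W05}, the convergence in Step 1 is smooth on compact subsets of $\{t<0\}$. Put $R(t)=\sqrt{2(n-k)(T-t)}$. It follows that, for $t<T$ close to $T$, the set
\[
M'_t=M_t\cap\{\dist(\cdot,\Gamma)<2R(t)\}
\]
is a smooth closed embedded hypersurface of multiplicity one, on which $\dist(\cdot,\Gamma)=(1+o(1))R(t)$. Being separated from the rest of $M_t$, these hypersurfaces form a smooth mean curvature flow. This flow disappears into $\Gamma$ at time $T$, with a cylindrical tangent flow at each point of $\Gamma$. After a shift of time, it is the required flow $\M'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
If such a flow existed, Proposition \ref{p:tube} would give a closed flow $\M'$ with cylindrical singularities and $\Sing(\M')=\Gamma_a$. This contradicts Theorem \ref{t:main}.

For the last assertion, suppose that every point of $\Gamma_a\times\{T\}$ is cylindrical, and let $p\in\Gamma_a$. Applying \eqref{e:expansion} to the points $(x,T)$ with $x\in\Gamma_a$, we see that the axis at $(p,T)$ contains $T_p\Gamma_a$. An axis has dimension at most $n-1$. So if $k=n-1$, every point of $\Gamma_a\times\{T\}$ is $k$-cylindrical.
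\end{proof}

\appendix

\section{A polynomial lemma}

\begin{Lem}\label{l:poly}
Let $B\subset\RR^k$ be a closed cube with sides parallel to the axes. There is a constant $C_B>1$ with the following property. If $P=\sum c_\beta y^\beta$ is a real polynomial of degree at most $d$, where $d\ge1$, and $E\subset B$ is measurable with $|E|\ge|B|/3$, then
\[
\max_\beta|c_\beta|\le C_B^{\,d}\sup_E|P| .
\]
\end{Lem}

\begin{proof}
The Remez inequality of Brudnyi and Ganzburg \cite{BG73} gives
\[
\sup_B|P|\le\Big(\frac{4k|B|}{|E|}\Big)^d\sup_E|P|\le(12k)^d\sup_E|P| .
\]
For a polynomial $h$ of degree at most $d$ in one variable, Bernstein's growth estimate gives $|h(z)|\le(2|z|+1)^d\sup_{[-1,1]}|h|$ for all $z\in\mathbb C$. We apply this in each variable in turn, after an affine change of that variable. It follows that $|P|\le C(B)^d\sup_B|P|$ on the closed unit polydisc in $\mathbb C^k$. By Cauchy's formula, the same bound holds for every coefficient of $P$.
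\end{proof}

\end{document}
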